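\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bFp}{\bar{\mathbb{F}}_p}
\newcommand{\bZp}{\bar{\mathbb{Z}}_p}
\newcommand{\bQp}{\bar{\mathbb{Q}}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fu}{\mathfrak{u}}
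\newcommand{\mup}{\boldsymbol{\mu}}
\newcommand{\LL}[1]{{}^L\!#1}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\Av}{\mathbb{E}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ur}{ur}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\spf}{Spf}

\begin{document}

\title{Counting non-abelian cocycles and crystalline lifts of prescribed Hodge type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be any prime and $K$ any $p$-adic field. We show that there is a single Hodge type in which every representation $G_K\to G_2(\bFp)$ has a crystalline lift, and that such Hodge types occur in every congruence class. The same holds, subject to the necessary condition on the abelianization, for every split reductive group with connected center and simply connected derived group.

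For all tame $L$-groups, we also construct lifts inside a given parabolic with Levi factor on a given component of a crystalline lifting ring. The main input is a sharp upper bound for the number of Galois cocycles valued in a unipotent radical over a finite field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a prime $p$, an extension $K/\Qp$ of finite degree $d$, and a split connected reductive group $G$ with maximal torus $T$ and Borel subgroup $B$. Given $\bar\rho:G_K\to G(\bFp)$, we ask in which Hodge types $\bar\rho$ has a crystalline lift. This is the local side of the weight part of Serre's conjecture \cite{GHS18}. Local lifts are also an input to global lifting theorems \cite{FKP21}.

For $\GL_n$, Emerton and Gee \cite{EG23} proved that regular crystalline lifts always exist. When $p\nmid 2n$, one can then change their weights by automorphic methods \cite{GHLS17}. For general $G$, Lin \cite{L22} lifted all semisimple $\bar\rho$, and Pa\v{s}k\=unas and Quast \cite{PQ24} constructed characteristic $0$ lifts without Hodge-theoretic conditions.

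Our starting point is the theorem of Lin \cite{L25}: for $p>3$, every $G_2$-valued $\bar\rho$ has a crystalline lift. Moreover, the lift can be kept inside a maximal parabolic, with Levi factor on a given component. Lin treats many classical groups in \cite{L23} and develops a computational approach, notably for $F_4$, in \cite{L26}. In \cite{L22} and \cite{L25}, the Hodge type of the lift is constrained by congruences that depend on $\bar\rho$.

Write $X=X_*(T)$ and $\Sigma=\Hom_{\Qp}(K,\bQp)$. A \emph{Hodge type} is a tuple $\lambda=(\lambda_\sigma)\in X^\Sigma$ of dominant cocharacters. We give the cyclotomic character Hodge--Tate weight $+1$, the opposite of the sign in \cite{L25}. We call $\lambda$ \emph{positive} if $\langle\lambda_\sigma,\alpha\rangle\ge1$ for all $\sigma$ and all simple roots $\alpha$. We call it \emph{strongly positive} if, in addition, for each simple $\alpha$ there is a $\sigma$ with $\langle\lambda_\sigma,\alpha\rangle\ge2$. A \emph{congruence class} is a coset of $mX^\Sigma$ for some $m\ge1$.

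\begin{mainthm}[Section \ref{sec:G2}]\label{thm:1}
Let $p$ and $K$ be arbitrary, and let $G=G_2$. Call a Hodge type \emph{universal} if every $\bar\rho:G_K\to G_2(\bFp)$ has a crystalline lift $G_K\to G_2(\bZp)$ of that Hodge type.
\begin{enumerate}
\item Every congruence class contains a congruence class whose positive members are all universal. If the residue field of $K$ is $\bF_2$, every strongly positive Hodge type is universal.
\item Every $\bar\rho$ has a crystalline lift with $1\le\langle\lambda_\sigma,\alpha\rangle\le p$ for all $\sigma$ and both simple roots $\alpha$.
\item Suppose $\bar\rho$ factors through a standard parabolic $P=L\ltimes U$. Let $r_1$ be a crystalline lift of its Levi factor whose $L$-dominant Hodge type $\lambda$ is positive. Assume that each simple root $\alpha$ outside $L$ has $\langle\lambda_\sigma,\alpha\rangle\ge2$ for some $\sigma$. Then $\bar\rho$ has a crystalline lift to $P(\bZp)$ whose Levi factor lies on the irreducible component of the crystalline lifting ring containing $r_1$.
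\end{enumerate}
\end{mainthm}

Part (3) extends the theorem of \cite{L25} to all primes and all parabolics. Here we read the hypothesis ``slightly less'' of \cite{L25} in the sense of \cite[\S6.3]{EG23}. Some gap of size $2$ is needed, since a tr\`es ramifi\'ee extension has no crystalline lift with weights $\{0,1\}$.

The proof uses nothing special about $G_2$. Part (1) is a case of the following theorem, which also covers $F_4$, $E_8$, $\GSp_{2n}$ and $\GL_n$. Say that $\bar\rho$ is \emph{compatible} with $\lambda$ if its image in $G^{\mathrm{ab}}$ agrees on inertia with the reduction of a crystalline character of weight $\lambda^{\mathrm{ab}}$. This is necessary for a crystalline lift of Hodge type $\lambda$ to exist.

\begin{mainthm}[Theorem \ref{thm:universal}]\label{thm:2}
Assume $G$ has connected center and simply connected derived group. Every congruence class contains a congruence class $\Omega$ with the following property. For every positive $\lambda\in\Omega$, every $\bar\rho:G_K\to G(\bFp)$ compatible with $\lambda$ has a crystalline lift of Hodge type $\lambda$.
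\end{mainthm}

The Breuil--M\'ezard conjecture suggests that all $\lambda$ far enough from the walls have this property. We prove this only when the residue field of $K$ is $\bF_2$. In general our proof gives no explicit modulus for $\Omega$.

\subsection{Lifting inside a parabolic}

The other results hold for the $L$-group $\LL G=G\rtimes\Gal(K_1/K)$ of any reductive group that splits over a tame extension $K_1/K$.

\begin{mainthm}[Theorems \ref{thm:parabolic}, \ref{thm:equidim}, \ref{thm:oneclass}]\label{thm:3}
Let $\LL P\subset\LL G$ be a standard parabolic, possibly $\LL G$ itself. For all $p$ and $K$:
\begin{enumerate}
\item Theorem \ref{thm:1}(3) holds for $\LL P$, with ``crystalline'' meaning crystalline over $K_1$;
\item the reduced Emerton--Gee stack of $\LL P$ is equidimensional of dimension $d\dim G/B$;
\item every parameter valued in $\LL P(\bFp)$ has a lift to $\LL P(\bZp)$ of positive Hodge type which is crystalline over $K_1$.
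\end{enumerate}
\end{mainthm}

\subsection{Overview of the method and comparison with \cite{L25}}

There are four steps.
\begin{itemize}
\item[(Step 1)] Bound the number of $G_K$-cocycles in a finite $p$-group by a sum over its irreducible characters.
\item[(Step 2)] Estimate this sum for a unipotent radical over $\bF_q$, uniformly in $q$.
\item[(Step 3)] Deduce a dimension bound for the Emerton--Gee stack of a parabolic, and obtain lifts by counting generators and relations.
\item[(Step 4)] Change the congruence class of the Hodge type by changing the triangulation of an ordinary potentially crystalline lift and then deforming.
\end{itemize}

In \cite{L25} the obstruction to lifting a cocycle is a quadratic equation, which is solved explicitly. This requires a Heisenberg quotient of the unipotent radical, and it excludes small primes. We only need the dimension of the space of solutions modulo $p$, so neither the nilpotency class nor the structure constants play a role.

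Step 1 is modeled on the Frobenius--Mednykh formula for surface groups. Yamagishi \cite{Ya95} proved an analogue for $p$-adic fields when the action is trivial, and Turaev \cite{Tu09} treated non-trivial actions for surfaces. Step 2 is a counting version of Steinberg's dimension argument for pairs of Borel subgroups. The presentation argument of Step 3 is standard; see \cite{PQ24}. Step 4 uses the mechanism of the infinite fern \cite{GM98,Ch13}; for $G$-valued triangulations see \cite{CMQ26}. The passage from generic points of the stack to all points comes from \cite{EG23}, and is also used in \cite{L26}.

\subsubsection{Example: $G=\GL_2$ and $K=\Qp$}
Let $\bar\rho$ be upper triangular, with diagonal $(\omega^a,\omega^b)$ on inertia. An upper triangular crystalline lift has weights congruent to $(a,b)$ modulo $p-1$. Take instead an upper triangular potentially crystalline lift of type $(\wt\omega^j,1)$. Its weights are congruent to $(a-j,b)$. Generically it has a second triangulation, with the same weights and with type $(1,\wt\omega^j)$. Nearby trianguline representations include crystalline ones with weights congruent to $(a-j,b+j)$, and these still lift $\bar\rho$.

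\subsection{Organization}

Sections \ref{sec:FM}, \ref{sec:degrees} and \ref{sec:count} contain the counting arguments. Section \ref{sec:stack} converts them into a dimension bound. We prove Theorem \ref{thm:3} in Section \ref{sec:lift}, Theorem \ref{thm:2} in Section \ref{sec:weights}, and Theorem \ref{thm:1} in Section \ref{sec:G2}.

Throughout, $E/\Qp$ is a finite extension with ring of integers $\cO$, uniformizer $\varpi$ and residue field $\bF$. We enlarge it whenever convenient. Representations, cocycles and sections are continuous.

\section{A Frobenius--Mednykh inequality for $p$-adic fields}\label{sec:FM}

\subsection{The inequality}

Put $\mup=\mu_{p^\infty}(\bar K)$ and fix an embedding $\bQ(\mup)\subset\mathbb C$. Complex characters of finite $p$-groups then take values in $\bQ(\mup)$, on which $G_K$ acts. If $G_K$ acts on a finite $p$-group $N$, call $\chi\in\Irr(N)$ \emph{equivariant} if $\chi(g\cdot n)=g(\chi(n))$ for all $g\in G_K$ and $n\in N$.

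\begin{thm}\label{thm:FM}
For every finite $p$-group $N$ with a $G_K$-action,
\[
|Z^1(G_K,N)|\le |N|^{d+1}\sum_{\chi\ \mathrm{equivariant}}\chi(1)^{-d}.
\]
\end{thm}

For an abelian $p$-group $A$ this is an equality. Indeed, Tate duality and the Euler characteristic formula give
\begin{equation}\label{eq:tate}
|Z^1(G_K,A)|=|A|^{d+1}\,|\Hom_{G_K}(A,\mup)|.
\end{equation}

\subsection{A twisted version}

The induction requires a more general statement. Let $1\to N\to\Pi\to G_K\to1$ be an extension of profinite groups, with $N$ a finite $p$-group. Let $\wt\Pi$ be the extension of $\Pi$ by $\mup$ defined by a cocycle $\beta\in Z^2(\Pi,\mup)$. A tilde denotes the preimage in $\wt\Pi$ of a subgroup of $\Pi$.

The group $\wt N$ is generated by the central subgroup $\mup$ and a finite $p$-group. Let $I(\wt\Pi)$ be the set of irreducible characters $\chi$ of $\wt N$ such that $\mup$ acts by its tautological character and $\chi(gng^{-1})=g(\chi(n))$ for all $g\in\wt\Pi$. For $x\in H^2(G_K,\mup)=\Qp/\bZ_p$, put $e(x)=\exp(2\pi ix)$. For a homomorphic section $s:G_K\to\Pi$, put $e(s)=e(s^*\beta)$.

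\begin{prop}\label{prop:twisted}
We have $\bigl|\sum_s e(s)\bigr|\le|N|^{d+1}\sum_{\chi\in I(\wt\Pi)}\chi(1)^{-d}$.
\end{prop}

Theorem \ref{thm:FM} is the case $\Pi=N\rtimes G_K$, $\beta=0$.

\begin{proof}
We use induction on $|N|$; the case $N=1$ is clear. Let $A\subset N$ be a minimal non-trivial normal subgroup of $\Pi$. It is central in $N$. Commutators in $\wt N$ define a $\Pi$-equivariant pairing $N\times A\to\mup$. By minimality, its restriction to $A\times A$ is trivial or perfect.

\emph{Case I: the restriction is trivial.} Then $\wt A$ is abelian. Let $\Psi$ be the set of homomorphisms $\wt A\to\mup$ that are the identity on $\mup$. It is a torsor under $\Hom(A,\mup)$, and $\Pi/A$ acts on it. For $\psi\in\Psi$, let $\Pi_\psi$ and $N_\psi$ be the stabilizers. Then $\wt\Pi_\psi/\ker\psi$ is an extension of $\Pi_\psi/A$ by $\mup$. Write $e_\psi$ for the corresponding function on sections.

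Let $\bar s$ be a section of $\Pi/A$, and let $\Psi^{\bar s}$ be the set of its fixed points. We claim that
\begin{equation}\label{eq:fourier}
\sum_{s\text{ lifting }\bar s}e(s)=|A|^{d+1}\sum_{\psi\in\Psi^{\bar s}}e_\psi(\bar s).
\end{equation}
Pulling back $\wt\Pi$ along $\bar s$ gives a class $o\in H^2(G_K,\wt A)$, and $e_\psi(\bar s)=e(\psi_*o)$. The set $\Psi^{\bar s}$ is empty or a torsor under $\Hom_{G_K}(A,\mup)$, which is the dual of $H^2(G_K,A)$. If $\bar s$ does not lift, the image of $o$ in $H^2(G_K,A)$ is non-zero, and both sides vanish.

Suppose $\bar s$ lifts to $s_0$. Its lifts are the $as_0$ with $a\in Z^1(G_K,A)$. We have $e(as_0)=e(\partial a)e(s_0)$, where $\partial$ is the connecting map of $0\to\mup\to\wt A\to A\to0$. Up to sign, $\partial$ is the cup product with the class of $\Psi$ in $H^1(G_K,\Hom(A,\mup))$. If $\Psi^{\bar s}$ is empty, then $\partial\neq0$ by duality, and both sides vanish. Otherwise $\partial=0$ and $e_\psi(\bar s)=e(s_0)$, so \eqref{eq:fourier} follows from \eqref{eq:tate}.

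Sum \eqref{eq:fourier} over $\bar s$. Only those $\psi$ for which $\Pi_\psi$ surjects onto $G_K$ contribute. For these $\psi$, induction gives
\[
\Bigl|\sum_se(s)\Bigr|\le\sum_\psi|N_\psi|^{d+1}\sum_{\phi\in I(\wt\Pi_\psi/\ker\psi)}\phi(1)^{-d}.
\]
By Clifford theory, $\chi=\operatorname{Ind}_{\wt N_\psi}^{\wt N}\phi$ is irreducible. It lies in $I(\wt\Pi)$ because $\Pi=N\Pi_\psi$. The pair $(\psi,\phi)$ contributes $|N|^{d+1}\chi(1)^{-d}/[N:N_\psi]$. A given $\chi$ comes from at most $[N:N_\psi]$ pairs, one for each element of the $N$-orbit of $\psi$. This proves the bound.

\emph{Case II: the restriction is perfect.} Let $C\subset N$ be the annihilator of $A$. Then $N=A\times C$, and $\wt N$ is the central product of $\wt A$ and $\wt C$. We may assume that a section $s_0$ exists. Put $\Pi'=C\,s_0(G_K)$.

Every section of $\Pi$ is uniquely $as'$, with $a\in Z^1(G_K,A)$ and $s'$ a section of $\Pi'$. All $s'$ induce the same action on $\wt A$. Therefore
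\[
\sum_se(s)=\mathcal G\sum_{s'}e(s'),\qquad \mathcal G=\sum_{a\in Z^1(G_K,A)}e(\partial a),
\]
where $\partial:H^1(G_K,A)\to H^2(G_K,\mup)$ is the connecting map of the central extension $\wt A$. Lifting $a+b$ by the product of lifts of $a$ and $b$ shows that $\partial(a+b)-\partial a-\partial b=b\cup a$. This cup product is perfect on $H^1(G_K,A)$. Hence
\[
|\mathcal G|^2=\sum_be(\partial b)\sum_ae(b\cup a)\le|B^1(G_K,A)|\,|Z^1(G_K,A)|=|A|^{d+2}.
\]
The last equality uses \eqref{eq:tate} and $A\cong\Hom(A,\mup)$.

The Heisenberg group $\wt A$ has a unique irreducible character $\theta$ on which $\mup$ acts tautologically. It has degree $|A|^{1/2}$ and vanishes outside $\mup$. So $\phi\mapsto\theta\phi$ embeds $I(\wt\Pi')$ in $I(\wt\Pi)$. Since $|\mathcal G|\le|A|^{d+1}\theta(1)^{-d}$, the result follows by induction applied to $\Pi'$.
\end{proof}

\section{Character degrees of maximal unipotent subgroups}\label{sec:degrees}

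The notation $H$, $T$, $U$ is local to this section. The symbol $\Av$ denotes an average over a finite set.

\subsection{Two inequalities for finite groups}

Let $\theta$ be an automorphism of a finite group $U$. For $x\in U$, put
\[
f_\pm(x)=|\{v\in U: x\theta(v)x^{-1}=v^{\pm1}\}|.
\]

\begin{lem}\label{lem:HY}
We have
\[
\sum_{\chi\circ\theta=\chi}\chi(1)^{-2}\le\bigl(\Av_xf_+(x)^{1/2}\bigr)^2,\qquad
\sum_{\chi\circ\theta=\bar\chi}\chi(1)^{-1}\le\bigl(\Av_xf_-(x)^{1/2}\bigr)^2.
\]
\end{lem}

\begin{proof}
Norms are taken for the uniform probability measure on $U$. Let $\pi$ be a unitary representation with character $\chi\in\Irr(U)$, and put $\hat\phi(\pi)=\Av_u\phi(u)\pi(u)$.

Let $\phi_x(u)$ be the number of $v$ with $vx\theta(v)^{-1}x^{-1}=u$. This function has mean $1$ and takes only the values $0$ and $f_+(x)$. So $\|\phi_x\|_2=f_+(x)^{1/2}$. For $\phi=\Av_x\phi_x$, Schur's lemma gives
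\[
\hat\phi(\pi)=\chi(1)^{-1}\,\Av_v\,\bar\chi(\theta(v))\pi(v).
\]
This is the scalar $\chi(1)^{-2}$ if $\chi\circ\theta=\chi$, and is $0$ otherwise. By Plancherel's formula, the first sum equals $\|\phi\|_2^2$. The triangle inequality gives the first bound.

Now let $\phi(u)$ be the number of $x$ with $x\theta(x)=u$. The equation $vx\,\theta(vx)=x\theta(x)$ is equivalent to $x\theta(v)x^{-1}=v^{-1}$. Thus $\phi(x\theta(x))=f_-(x)$, and
\[
\|\phi\|_{3/2}^{3/2}=\Av_x\,\phi(x\theta(x))^{1/2}=\Av_xf_-(x)^{1/2}.
\]
If $\chi\circ\theta=\bar\chi$, then $\pi\circ\theta=J\bar\pi J^{-1}$ for a unitary matrix $J$. Schur orthogonality gives $\hat\phi(\pi)=\chi(1)^{-1}J^{t}J^{-1}$. The Hausdorff--Young inequality \cite[Theorem 31.22]{HR70} states that
\[
\sum_\pi\dim\pi\cdot\operatorname{tr}|\hat\phi(\pi)|^3\le\|\phi\|_{3/2}^3.
\]
Each $\chi$ with $\chi\circ\theta=\bar\chi$ contributes $\chi(1)^{-1}$ to the left side.
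\end{proof}

\subsection{Groups of Lie type}

Let $\mathbf H$ be a connected reductive group over $\bF_q$, with a Borel subgroup $\mathbf{TU}$ over $\bF_q$. Let $H$, $T$, $U$, $\mathsf N$ be the groups of $\bF_q$-points of $\mathbf H$, $\mathbf T$, $\mathbf U$, $N_{\mathbf H}(\mathbf T)$, and put $W=\mathsf N/T$. The Bruhat decomposition reads $H=\bigsqcup_{n\in\mathsf N}UnU$. Let $c$ be an $\bF_q$-automorphism of $\mathbf H$ that preserves $\mathbf T$ and $\mathbf U$.

\begin{lem}\label{lem:CS}
Let $F:H\to\mathbb R_{\ge0}$ satisfy $F(h^{-1}gc(h))=F(g)$ for all $g,h$. Then
\[
\Av_{t\in T}\bigl(\Av_{x\in U}F(xt)^{1/2}\bigr)^2\le|W|\,\Av_{g\in H}F(g).
\]
\end{lem}

\begin{proof}
Let $m_t(g)$ be the number of cosets $hU$ with $h^{-1}gc(h)\in Ut$. For any function $\phi$ with the same invariance as $F$, we have $\Av_gm_t(g)\phi(g)=\Av_x\phi(xt)$. In particular,
\begin{align*}
a(t,t'):=\Av_gm_t(g)m_{t'}(g)
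&=|U|^{-2}\,|\{(x,x',h)\in U^2\times H: xtc(h)t'^{-1}x'^{-1}=h\}|\\
&=|\{n\in\mathsf N: n^{-1}tc(n)=t'\}|.
\end{align*}
For the last equality, the double coset $UnU$ contributes $1$ if it is stable under $h\mapsto tc(h)t'^{-1}$, and $0$ otherwise. By Cauchy--Schwarz,
\[
\bigl(\Av_xF(xt)^{1/2}\bigr)^2\le a(t,t)\,\Av_g\bigl[F(g)\mathbf 1_{m_t(g)>0}\bigr].
\]
Fix $g$. Any two elements $t,t'$ with $m_t(g)m_{t'}(g)>0$ have $a(t,t')>0$. So they lie in one orbit for the twisted conjugation action of $\mathsf N$ on itself. Since $a(t,t)$ is the order of the stabilizer of $t$, the sum of $a(t,t)$ over these $t$ is at most $|\mathsf N|$. Now average over $t$.
\end{proof}

\begin{prop}\label{prop:degrees}
Let $\kappa$ be the number of unipotent conjugacy classes of $H$.
\begin{enumerate}
\item The sum of $\chi(1)^{-2}$ over the $T$-orbits in $\Irr(U)$ is at most $|W|\kappa$.
\item The sum of $\chi(1)^{-1}$ over the $T$-orbits that contain some $\chi$ with $\chi\circ c=\bar\chi$ is at most $|W|\kappa$.
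\end{enumerate}
\end{prop}

\begin{proof}
In (1) take $c=1$ and the sign $+$. In (2) take the sign $-$. Let $F(g)$ be the number of unipotent $v\in H$ with $gc(v)g^{-1}=v^{\pm1}$. For fixed $v$, the set of such $g$ is empty or a coset of the centralizer of $v$. So $\Av_gF(g)\le\kappa$.

Apply Lemma \ref{lem:HY} to $\theta=\Ad(t)\circ c$, for which $f_\pm(x)\le F(xt)$, and average over $t$. By Lemma \ref{lem:CS}, the right side becomes at most $|W|\kappa$. A character in one of the orbits under consideration occurs on the left for $t$ in exactly one coset of its stabilizer. So each such orbit has total weight $1$.
\end{proof}

\section{Counting cocycles in a unipotent radical}\label{sec:count}

\subsection{Irreducible parameters}

Let $G$ be a pinned split connected reductive group over $\cO$. Let $K_1/K$ be a finite tame Galois extension whose group $\Delta$ acts on $G$ by pinned automorphisms. For a group $H$ with $\Delta$-action, put $\LL H=H\rtimes\Delta$. A \emph{parameter} is a homomorphism $G_K\to\LL H(A)$ lifting $G_K\to\Delta$. Standard parabolics are always assumed $\Delta$-stable. For Theorems \ref{thm:1} and \ref{thm:2} one may take $\Delta=1$.

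Let $Q=M\ltimes N$ be a standard parabolic, and let $S$ be the largest central torus of $M$ fixed by $\Delta$. A parameter $r:G_K\to\LL M(\bFp)$ is \emph{irreducible} if its image normalizes no proper parabolic of $M$. For $s\in S(\bFp)$, put $r_s=r\cdot\ur_s$, where $\ur_s$ is the unramified character sending Frobenius to $s$. If $r$ is irreducible, so is $r_s$.

We use two standard facts over $\bFp$.
\begin{itemize}
\item For a non-trivial unipotent subgroup $V\subset M$, some proper parabolic of $M$ is stable under every automorphism of $M$ that preserves $V$ \cite{BT71}.
\item Every automorphism of a connected linear algebraic group preserves a Borel subgroup. A semisimple automorphism preserves a Borel subgroup together with a maximal torus in it \cite[7.2, 7.5]{St68}.
\end{itemize}

\begin{lem}\label{lem:irred}
Let $r:G_K\to\LL M(\bFp)$ be irreducible.
\begin{enumerate}
\item The parameter $r$ is tame.
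\item Let $A$ be a normal subgroup of $r(G_K)$ with cyclic quotient. Then $C=(M^A)^\circ$ is a torus, and $(C^{G_K})^\circ=S$.
\item The image of $r$ normalizes a maximal torus of $M$.
\end{enumerate}
Up to $M$-conjugacy and the twists $r\mapsto r_s$, there are only finitely many irreducible parameters.
\end{lem}

\begin{proof}
Fixed-point groups are given their reduced structure. By the first fact, $r(G_K)$ normalizes no non-trivial unipotent subgroup of $M$. Applying this to the image of wild inertia gives (1).

In (2), $G_K$ acts on $C$ through a cyclic group, so it preserves a Borel subgroup of $C$. The unipotent radical of that subgroup must be trivial. Hence $C$ is a torus. A $G_K$-fixed cocharacter of $C$ defines a stable parabolic of $M$, so it is central. This proves (2).

Let $\tau$ be the image of a fixed generator of tame inertia, and take $A=\langle\tau\rangle$. The element $\tau$ preserves a Borel pair $(B',T')$ of $M$. The sum of the positive coroots of this pair is a regular cocharacter of $C$. Therefore $Z_M(C)=T'$, which gives (3).

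Let $q_K$ be the order of the residue field of $K$. The eigenvalues of $\tau$ in a faithful representation are permuted by $x\mapsto x^{q_K}$, so $\tau$ has bounded order. This order is prime to $p$, so there are finitely many choices for $\tau$ up to conjugacy. Given $\tau$, the image $\phi$ of a fixed Frobenius element lies in one of finitely many cosets of $C$. Since $\phi$ has finite order, (2) gives $C=(1-\phi)C\cdot S$. Thus every element of $C\phi$ is $C$-conjugate to an element of $S\phi$.
\end{proof}

\subsection{The count}

\begin{thm}\label{thm:count}
Let $r:G_K\to\LL M(\bF)$ be irreducible over $\bFp$. As $\bF_q$ runs over the finite extensions of $\bF$,
\[
\sum_{s\in S(\bF_q)}|Z^1(G_K,N(\bF_q)_{r_s})|=O\bigl(q^{\dim S+(d+1)\dim N}\bigr),
\]
where the subscript indicates that $G_K$ acts through $r_s$.
\end{thm}

\begin{proof}
Let $Z(s)$ be the sum of $\chi(1)^{-d}$ over the equivariant characters of $N(\bF_q)_{r_s}$. By Theorem \ref{thm:FM}, it suffices to prove $\sum_sZ(s)=O(q^{\dim S})$.

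\emph{Reduction to a maximal unipotent subgroup.} Let $K^\sharp$ be the compositum of $K(\mu_p)$ and the unramified $\bZ_p$-extension of $K$. Put $A=r_s(G_{K^\sharp})$. Since $r_s$ is tame, $A$ is solvable of order prime to $p$. The quotient $r_s(G_K)/A$ is cyclic.

The $\bF_q$-group $H=(G^A)^\circ$ is reductive \cite[Theorem 2.1]{PY02}. The parabolic $Q$ is defined by a cocharacter of $S\subset H$. Hence $Q\cap H$ is a parabolic of $H$, with Levi subgroup $(M^A)^\circ$ and unipotent radical $N^A$. By Lemma \ref{lem:irred}(2), it is a Borel subgroup. Put $U=N^A(\bF_q)$.

The cyclotomic character has pro-$p$ image on $G_{K^\sharp}$. So each element of $A$ is the image of an element of $G_K$ that acts trivially on $\mup$. Equivariant characters of $N(\bF_q)$ are therefore $A$-invariant. The Glauberman correspondence \cite[Theorem 13.1]{Is76} is a canonical bijection $\chi\mapsto\chi^*$ from the $A$-invariant irreducible characters of $N(\bF_q)$ onto $\Irr(U)$, and $\chi^*$ is a constituent of $\chi|_U$. Being canonical, it commutes with field automorphisms and with group automorphisms that normalize $A$. Thus
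\[
Z(s)\le\sum_{\chi^*\in\Irr(U)\ \mathrm{equivariant}}\chi^*(1)^{-d}.
\]

\emph{The bound for fixed $s$.} View $U$ inside the adjoint group $H_\ad$. Let $T_\ad$ be the image of $(M^A)^\circ$ there, and put $Y=T_\ad(\bF_q)$. Consider the $Y$-orbits in $\Irr(U)$ that contain an equivariant character. The sum of $\chi^*(1)^{-d}$ over these orbits is at most the constant $|W|\kappa$ of Proposition \ref{prop:degrees} for $H_\ad$. For $d\ge2$, this follows from part (1). For $d=1$, some element of $G_{\Qp}$ acts on $\mup$ by inversion. We apply part (2) with $c$ the action of that element.

The constant is bounded independently of $q$ and $s$. Indeed, there are finitely many possible $H_\ad$ over $\bFp$, each has finitely many unipotent classes \cite{Lu76}, and Lang's theorem bounds the number of rational classes in each of them.

Let $\chi^*$ be equivariant, with stabilizer $Y'\subset Y$. The equivariant members of its orbit are indexed by $(Y/Y')^{G_K}$. The action of $G_K$ factors through a cyclic group, so invariants and coinvariants have the same order. Hence $|(Y/Y')^{G_K}|\le|Y^{G_K}|$. Since $G_K$ permutes a basis of $X^*(T_\ad)$, the group $T_\ad^{G_K}$ is a torus. By Lemma \ref{lem:irred}(2), it is the image of $S$. Its dimension is the rank $\ell(\Psi_s)$ of the lattice spanned by the set $\Psi_s$ of weights of $S$ on $\Lie N^A$. We obtain $Z(s)=O(q^{\ell(\Psi_s)})$, uniformly in $s$.

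\emph{Summation over $s$.} Choose $g\in G_K$ with image $(0,1)$ in the unramified quotient $\bZ_p\times\prod_{l\ne p}\bZ_l$. Then $g^{p-1}\in G_{K^\sharp}$, so $r(g^{p-1})s^{p-1}\in A$. For $\psi\in\Psi_s$, it follows that $\psi(s)^{1-p}$ is an eigenvalue of $r(g^{p-1})$ on $\Lie N$. So for each of the finitely many possible sets $\Psi$, the $s$ with $\Psi_s=\Psi$ lie in a fixed subvariety of $S$ of codimension $\ell(\Psi)$. They contribute $O(q^{\dim S})$ in total.
\end{proof}

\section{Dimension estimates for Emerton--Gee stacks}\label{sec:stack}

\subsection{The stacks}

Let $\cX_n$ be the stack of rank $n$ projective \'etale $(\varphi,\Gamma)$-modules for $K$. Here $\Gamma\cong\bZ_p$, with generator $\gamma$. Test algebras $A$ are of finite type over some $\cO/\varpi^a$. We use the following results of \cite{EG23}.
\begin{itemize}
\item[(EG1)] The stack $\cX_{n,\red}$ is algebraic and of finite presentation over $\bF$ (Theorem 5.5.12).
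\item[(EG2)] The Herr complex of a module over $A$ is quasi-isomorphic to a complex $M^0\to M^1\to M^2$ of finite projective $A$-modules, compatibly with finite type base change (Theorem 5.1.22).
\item[(EG3)] Restriction to a finite extension of $K$ is a representable morphism of finite presentation (Lemma 3.7.5).
\item[(EG4)] For fixed Hodge--Tate weights, $\cX_n$ has a closed substack, $p$-adic formal algebraic of finite type over $\cO$, whose $\bZp$-points are the crystalline representations with these weights. The same holds for semistable representations (Theorem 4.8.12).
\end{itemize}

Let $H$ be a smooth affine $\cO$-group with connected fibers and a $\Delta$-action. An object of $\cX_H(A)$ is an $\LL H$-torsor $D$ over the coefficient ring $\mathbf A_{K,A}$ of \cite{EG23}, with commuting semilinear actions of $\varphi$ and $\gamma$. We require the associated module $D(V)$ to be an \'etale $(\varphi,\Gamma)$-module for every representation $V$. The data include an identification of the induced $\Delta$-torsor with the one attached to $G_K\to\Delta$.

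If $A$ is a finite local ring, Fontaine's equivalence and Lang's theorem identify $\cX_H(A)$ with the groupoid of parameters $G_K\to\LL H(A)$ modulo $H(A)$. These stacks are studied in \cite{L23B,Mi24}. We include the short proof of the finiteness properties we need.

\begin{prop}\label{prop:rep}
\begin{enumerate}
\item For a faithful representation $\LL G\to\GL_n$, the morphism $\cX_G\to\cX_n$ is affine and of finite type.
\item For a standard parabolic $P=L\ltimes U$, the morphism $\cX_P\to\cX_L$ is representable by algebraic stacks of finite presentation.
\end{enumerate}
In particular, $\cX_{P,\red}$ is an algebraic stack of finite presentation over $\bF$.
\end{prop}

\begin{proof}
(1) The quotient $(\GL_n\times\Delta)/\LL G\cong\GL_n/G$ is affine, since $G$ is reductive. Write it as the zero fiber of an equivariant polynomial map $V_1\to V_2$ between representations of $\GL_n\times\Delta$. A point of $\cX_n(A)$, together with the fixed $\Delta$-torsor, defines modules $D(V_i)$. By (EG2), their functors of $(\varphi,\Gamma)$-invariant sections are affine $A$-schemes of finite type. The fiber of $\cX_G$ is the zero fiber of the induced map between these schemes.

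(2) Filter $U$ by normal subgroups of $\LL P$ whose successive quotients are representations of $\LL L$. It suffices to treat one step $H\to H'$, with kernel such a representation $V$. Let $D'\in\cX_{H'}(A)$. Since $\spec\mathbf A_{K,A}$ is affine, the underlying torsor lifts to $\LL H$, uniquely up to isomorphism. For the same reason, $\varphi$ and $\gamma$ lift separately.

Their commutator is an element $z$ of degree $2$ in the Herr complex $C^\bullet$ of $D'(V)$. Changing the lifts by $c\in C^1$ changes $z$ by $dc$. Automorphisms of the lifted torsor act through $C^0$. Continuity of the $\Gamma$-action is automatic for extensions, as in \cite[Lemma 5.1.2]{EG23}. So the fiber over $D'$ is $[\{c\in C^1:dc=-z\}/C^0]$. By (EG2) we may replace $C^\bullet$ by $M^\bullet$, and we obtain an algebraic stack of finite presentation.
\end{proof}

\begin{lem}\label{lem:dim}
Let $\cY$ be an algebraic stack of finite presentation over $\bF$.
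\begin{enumerate}
\item If $\sum_{y\in\cY(\bF_q)/\cong}|\operatorname{Aut}y|^{-1}=O(q^b)$, then $\dim\cY\le b$.
\item Suppose $\cY$ is closed in $\cX_H$, and let $\bar\rho\in\cY(\bF)$. Let $R_\cY$ be the quotient of the universal lifting ring $R^\square_{\bar\rho}$ cut out by $\cY$. Then $\dim R_\cY=\dim_{\bar\rho}\cY+\dim H_\bF$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a smooth surjection $V\to\cY$ of relative dimension $m$, with $V$ affine. Its fibers form a bounded family, so they have $O(q^m)$ rational points, uniformly. In (1) we get $|V(\bF_q)|=O(q^{b+m})$, and the Lang--Weil estimate applies.

For (2), enlarge $\bF$ so that $\bar\rho$ lifts to $v\in V(\bF)$. The formal scheme of deformations of $v$ together with a framing is formally smooth of relative dimension $\dim H_\bF$ over $\widehat V_v$. It is also formally smooth of relative dimension $m$ over $\spf R_\cY$.
\end{proof}

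From now on, dimensions of group schemes are relative to $\cO$.

\subsection{The upper bound}

\begin{thm}\label{thm:upper}
For every standard parabolic $P$, we have $\dim\cX_{P,\red}\le d\dim G/B$. The points that are not conjugate into $\LL B$ lie in a closed subset of dimension less than $d\dim G/B$.
\end{thm}

\begin{proof}
Let $Q=M\ltimes N\subset P$ be a standard parabolic, and let $r$ be an irreducible parameter for $M$. The twists $r_s$ define a morphism $S_\bF\to\cX_M$. Put $\cZ=S_\bF\times_{\cX_M}\cX_Q$. This stack is of finite presentation, by Proposition \ref{prop:rep}. Its fiber over $s\in S(\bF_q)$ has groupoid of points $[Z^1(G_K,N(\bF_q)_{r_s})/N(\bF_q)]$. Theorem \ref{thm:count} and Lemma \ref{lem:dim}(1) give
\[
\dim\cZ\le\dim S+d\dim N.
\]

The morphism $\cZ\to\cX_P$ is injective on automorphism groups, so its fibers are algebraic spaces. The central torus $S$ acts freely on them, by changing the identification of the Levi quotient with $r_s$. Hence the image of $\cZ$ has dimension at most $d\dim N$.

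Every $\LL P$-valued parameter is conjugate into some $\LL Q$ with irreducible Levi factor: take $Q$ minimal. By Lemma \ref{lem:irred}, finitely many of these images cover $\cX_{P,\red}$. Finally, $\dim N\le\dim G/B$, with equality only for $Q=B$.
\end{proof}

\subsection{Crystalline loci}

The Hodge type of a de Rham parameter is that of its restriction to $G_{K_1}$. It is a tuple $\lambda$ of dominant cocharacters indexed by the embeddings $\sigma$ of $K_1$. Positivity is defined as in the introduction.

Fix a finite Galois extension $K'/K$ containing $K_1$, a positive $\lambda$, and $*\in\{\cris,\st\}$. Say that a parameter has \emph{type} $(*,K',\lambda)$ if it has Hodge type $\lambda$ and is crystalline, respectively semistable, over $K'$.

For $\bar\rho:G_K\to\LL G(\bF)$, the lifts of this type are the $\bZp$-points of a reduced $\cO$-flat quotient $R^{*,K',\lambda}_{\bar\rho}$ of $R^\square_{\bar\rho}$. If non-zero, this ring is equidimensional of dimension
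\begin{equation}\label{eq:BG}
1+\dim G+d\dim G/B.
\end{equation}
This is \cite[Theorem A and \S3.3]{BG19}, applied to the finitely many inertial types that are trivial over $K'$.

\begin{prop}\label{prop:locus}
There is a closed substack $\cY^{*,K',\lambda}\subset\cX_G$, algebraic and of finite presentation over $\bF$, with the following properties.
\begin{enumerate}
\item Its $\bFp$-points are exactly the parameters that have a lift of type $(*,K',\lambda)$.
\item The morphism $\spf R^{*,K',\lambda}_{\bar\rho}/\varpi\to\cX_G$ factors through it.
\end{enumerate}
Its underlying space is a union of irreducible components of $\cX_{G,\red}$.
\end{prop}

\begin{proof}
Let $V_0$ be a faithful representation of $\LL G$. Let $V_1,\dots,V_m$ be Weyl modules of $G$ whose highest weights span $X^*(T)_\bQ$. A dominant cocharacter is determined by its weights on the $V_i$. Over $K'$, an object of $\cX_G$ becomes a $G$-torsor. Let $\cY'\subset\cX_G$ be the closed substack on which the module over $K'$ attached to each $V_i$ lies in the substack (EG4) with weights $V_i\circ\lambda$.

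By (EG3) and Proposition \ref{prop:rep}(1), $\cY'$ is a $p$-adic formal algebraic stack of finite type. Its $\bZp$-points are the parameters of type $(*,K',\lambda)$. Let $\cY''$ be its $\cO$-flat part, and let $\cY^{*,K',\lambda}$ be the special fiber of $\cY''$. Every closed point of an $\cO$-flat algebra that is topologically of finite type lifts to a $\bZp$-point. Applying this to a smooth chart gives (1). The ideal of $R^{*,K',\lambda}_{\bar\rho}$ defined by $\cY''$ vanishes at all $\bZp$-points, so it is zero. This gives (2).

By (2), \eqref{eq:BG} and Lemma \ref{lem:dim}(2), the stack $\cY^{*,K',\lambda}$ has dimension at least $d\dim G/B$ at each of its $\bFp$-points. The last assertion now follows from Theorem \ref{thm:upper}.
\end{proof}

\section{Lifting non-abelian cocycles}\label{sec:lift}

Let $P=L\ltimes U$ be a standard parabolic, and put $\fu=\Lie U$. Hodge types for $L$ are represented by $L$-dominant cocharacters. Unless stated otherwise, ``positive'' refers to all simple roots of $G$.

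\subsection{A crystallinity criterion}

For an algebraic group $H$ over $E$, an \emph{$H$-module} is an exact tensor functor $D$ from representations of $H$ to $(\varphi,\Gamma)$-modules over the Robba ring. A representation $\rho:G_K\to H(E)$ gives an $H$-module $D_\rig(\rho)$.

By Berger \cite{Be08a,Be08b}, there is an exact tensor functor $W^+_{\mathrm{dR}}$ from $(\varphi,\Gamma)$-modules to $B^+_{\mathrm{dR}}$-representations of $G_K$. De Rham modules are potentially semistable, and $D_{\mathrm{pst}}$ is an exact tensor equivalence from them to filtered $(\varphi,N,G_K)$-modules. Criteria like the following appear in \cite[Lemma 6.3.1]{EG23}, \cite{L21} and \cite{CMQ26}.

\begin{lem}\label{lem:crys}
Let $D$ be a $P$-module whose Levi quotient $D_L$ is semistable of positive Hodge type $\lambda$. Then $D$ is semistable of Hodge type $\lambda$. If $D_L$ is crystalline and $D_\cris(D_L(\fu))^{\varphi=p^{-1}}=0$, then $D$ is crystalline.
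\end{lem}

\begin{proof}
The functor $W^+_{\mathrm{dR}}\circ D$ is given by a cocycle valued in $P(B^+_{\mathrm{dR}}\otimes E)$. Let $V$ be a graded piece of the lower central series of $\fu$. The $t$-adic graded pieces of $W^+_{\mathrm{dR}}(D_L(V))$ are sums of $\mathbb C_p(j)$ with $j\ge1$. By Tate's theorem, this module has no cohomology in degrees $0$ and $1$. So we can conjugate the cocycle into $L$, one step of the series at a time. Hence $D$ is de Rham of Hodge type $\lambda$.

Every representation $V'$ of $P$ is a successive extension of representations of $L$. Inertia therefore acts unipotently on $D_{\mathrm{pst}}(D(V'))$. It also acts through a finite group, so it acts trivially. Thus $D$ is semistable.

The monodromy operators form a derivation of the tensor functor $D_\st\circ D$. They are thus given by an element $n\in D_\st(D(\Lie P))$ with $\varphi(n)=p^{-1}n$. If $D_L$ is crystalline, then $n\in D_\st(D(\fu))$. If $n\neq0$, its leading term for the lower central series is a non-zero element of $D_\cris(D_L(\fu))^{\varphi=p^{-1}}$.
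\end{proof}

\subsection{The lifting theorem}

\begin{thm}\label{thm:parabolic}
Let $\bar\rho:G_K\to\LL P(\bF)$ be a parameter with Levi factor $\bar r$. Let $\lambda$ be positive, and let $\spec R$ be an irreducible component of $\spec R^{*,K',\lambda}_{\bar r}$. Then $\bar\rho$ has a lift $\rho:G_K\to\LL P(\bZp)$ whose Levi factor is a point of $\spec R$.

Any such $\rho$ has type $(\st,K',\lambda)$. It has type $(\cris,K',\lambda)$ if $*=\cris$ and each simple root $\alpha$ outside $L$ has $\langle\lambda_\sigma,\alpha\rangle\ge2$ for some $\sigma$.
\end{thm}

\begin{proof}
Let $R^\square_{\bar\rho}$ be the universal ring for $\LL P$-valued lifts. The map $R^\square_{\bar r}\to R^\square_{\bar\rho}$ has relative tangent space $Z^1(G_K,\fu_\bF)$ and obstruction space $H^2(G_K,\fu_\bF)$, where $G_K$ acts through $\bar\rho$. Let $a$ and $b$ be their dimensions. The usual presentation argument gives
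\[
R':=R^\square_{\bar\rho}\otimes_{R^\square_{\bar r}}R\cong R[[x_1,\dots,x_a]]/(f_1,\dots,f_b).
\]
By the Euler characteristic formula, $a-b=(d+1)\dim U$. With \eqref{eq:BG} for $L$, we get
\begin{equation}\label{eq:lower}
\dim R'\ge1+\dim P+d\dim G/B.
\end{equation}

Let $\cY\subset\cX_P$ be the preimage of the substack $\cY^{*,K',\lambda}\subset\cX_L$. By Proposition \ref{prop:rep}(2), it is algebraic and of finite presentation over $\bF$. The ring $R'/\varpi$ is a quotient of $R_\cY$. Lemma \ref{lem:dim}(2) and Theorem \ref{thm:upper} give
\begin{equation}\label{eq:upper}
\dim R'/\varpi\le\dim P+\dim_{\bar\rho}\cX_{P,\red}\le\dim P+d\dim G/B.
\end{equation}
So $\varpi$ is not nilpotent in $R'$. A closed point of $\spec R'[1/p]$ gives the required lift $\rho$. Let $r$ be its Levi factor.

Apply Lemma \ref{lem:crys} over $K'$. It remains to check, under the last hypothesis, that $D_\cris(\fu\circ r)$ has no part of slope $-1$. Decompose $\fu$ into weight spaces for $Z(L)^\circ$. The roots in one weight space $V$ all involve a common simple root outside $L$. So the Hodge--Tate weights of $V\circ r$ are at least $1$ at every embedding, and at least $2$ at some embedding.

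Let $D'$ be the slope $-1$ quotient of $D_\cris(V\circ r)$. It is free over $K'_0\otimes E$, where $K'_0\subset K'$ is the maximal subfield unramified over $\Qp$. Its filtration jumps are at most $-1$, and at most $-2$ at one embedding. If $D'\neq0$, then $t_H(D')<t_N(D')$. This is impossible for a quotient of a weakly admissible module.
\end{proof}

\subsection{Equidimensionality}

\begin{lem}\label{lem:base}
\begin{enumerate}
\item Every irreducible parameter $\bar r:G_K\to\LL L(\bFp)$ has a potentially crystalline lift of positive Hodge type.
\item Every parameter $\bar\delta:G_K\to\LL T(\bFp)$ has a lift of type $(\cris,K_1,\lambda)$ with $\lambda$ strongly positive.
\end{enumerate}
\end{lem}

\begin{proof}
Compare \cite{L22}. We begin with two observations. First, if $Y$ is a lattice with a finite $G_K$-action, then $H^2(G_K,Y\otimes\bQ_l/\bZ_l)=0$ for every prime $l$. Indeed, its dual is $\Hom_{G_K}(Y,\bZ_l(1))=0$.

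Second, let $G_K$ act on $T$ through a finite quotient $\Gal(K'/K)$. Choose one extension $\sigma'$ to $K'$ of each embedding of $K$. Let $\xi\in X^\Delta$ be strictly dominant and sufficiently divisible. The character $\prod_{\sigma'}\xi\circ\sigma'\circ\chi_{\mathrm{LT}}$ of $G_{K'}$, built from a Lubin--Tate character, is crystalline and residually trivial. Its corestriction is represented by a residually trivial cocycle $c_\xi:G_K\to T(\bZp)$. The restriction of $c_\xi$ to $G_{K'}$ is crystalline, with weight $\xi$ at each $\sigma'$.

(1) By Lemma \ref{lem:irred}(3), we may assume that $\bar r$ normalizes $T$. Consider the group generated by $T(\bZp)_{\mathrm{tors}}$, the Tits lifts of the simple reflections of $L$, and $\Delta$. It surjects onto the normalizer of $T$ in $\LL L(\bFp)$, with kernel $X\otimes\Qp/\bZ_p$. By the first observation, $\bar r$ has a lift $r_0$ to this group, with finite image. Let $K'$ be the field cut out by $r_0$, and let $G_K$ act on $T$ through $r_0$. Then $c_\xi r_0$ is crystalline over $K'$, with Hodge type $\xi$ at every embedding.

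(2) Apply the first observation to the kernel of $\operatorname{Ind}_{K_1}^KX\to X$. It shows that the class of $\bar\delta$ is the corestriction of a character $G_{K_1}\to T(\bFp)$. Lift this character to a crystalline one and corestrict. Then multiply by $c_\xi$, for $K'=K_1$ and $\xi$ large.
\end{proof}

\begin{thm}\label{thm:equidim}
The stack $\cX_{P,\red}$ is equidimensional of dimension $d\dim G/B$. Each irreducible component contains an $\LL B$-valued point that lies on no other component.
\end{thm}

\begin{proof}
Let $\bar\rho$ be a point, with Levi factor $\bar r$. Conjugate $\bar r$ into a standard parabolic of $\LL L$ with irreducible Levi factor. Lemma \ref{lem:base}(1) and Theorem \ref{thm:parabolic}, applied to the group $L$, show that $R^{\st,K',\lambda}_{\bar r}\ne0$ for some $K'$ and some positive $\lambda$. Now \eqref{eq:lower} and \eqref{eq:upper} force $\dim_{\bar\rho}\cX_{P,\red}=d\dim G/B$. The second assertion then follows from Theorem \ref{thm:upper}.
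\end{proof}

For each irreducible component $\cC$ of $\cX_{G,\red}$, fix such a point $\bar\rho_\cC$, and let $\bar\delta_\cC$ be its image in $\LL T$. Proposition \ref{prop:locus} gives the following.

\begin{cor}\label{cor:spread}
If $\bar\rho_\cC$ has a lift of type $(*,K',\lambda)$ with $\lambda$ positive, then so does every point of $\cC(\bFp)$.
\end{cor}

\begin{thm}\label{thm:oneclass}
For every parameter $\bar\rho:G_K\to\LL P(\bFp)$, there is a parameter $\bar\delta:G_K\to\LL T(\bFp)$ with the following property. If $\bar\delta$ has a lift of type $(\cris,K_1,\lambda)$ with $\lambda$ strongly positive, then $\bar\rho$ has an $\LL P$-valued lift of the same type. Such $\lambda$ exist. If $P=G$ and $\bar\rho\in\cC$, one can take $\bar\delta=\bar\delta_\cC$.
\end{thm}

\begin{proof}
Suppose $P=G$ and $\bar\rho\in\cC$. Theorem \ref{thm:parabolic} for the Borel subgroup lifts $\bar\rho_\cC$, and Corollary \ref{cor:spread} then lifts $\bar\rho$. In general, apply this case to the Levi factor of $\bar\rho$, and then apply Theorem \ref{thm:parabolic} to $P$. The existence of $\lambda$ is Lemma \ref{lem:base}(2).
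\end{proof}

\section{Prescribing the Hodge type}\label{sec:weights}

In this section $\Delta=1$. Let $k$ be the residue field of $K$, of order $q_K$, and let $\pi$ be a uniformizer. We view characters of $G_K$ as characters of $K^\times$, normalized so that the cyclotomic character is $z\mapsto N_{K/\Qp}(z)\,|z|$, where $|\pi|=q_K^{-1}$.

Fix $\sigma_0\in\Sigma$. Let $\omega:\cO_K^\times\to\cO^\times$ be the Teichm\"uller lift of $\bar\sigma_0$. Define $0\le i(\sigma)<[k:\bF_p]$ by $\bar\sigma=\bar\sigma_0^{p^{i(\sigma)}}$. For $\lambda\in X^\Sigma$, put
\[
z^\lambda=\prod_\sigma\lambda_\sigma(\sigma(z))\in T(E),\qquad[\lambda]=\sum_\sigma p^{i(\sigma)}\lambda_\sigma\in X/(q_K-1)X.
\]
A $T$-valued character is crystalline of weight $\lambda$ if and only if it equals $z^\lambda$ on $\cO_K^\times$. Every $\bar\delta:G_K\to T(\bFp)$ restricts on $\cO_K^\times$ to the reduction of $\mu\circ\omega$ for a unique $\mu\in X/(q_K-1)X$. We call $\mu$ the \emph{class} of $\bar\delta$. Then $\bar\delta$ has a crystalline lift of weight $\lambda$ if and only if $[\lambda]=\mu$.

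\subsection{One congruence condition, and small weights}

\begin{cor}\label{cor:small}
Let $\bar\rho:G_K\to G(\bFp)$.
\begin{enumerate}
\item There is $\mu\in X/(q_K-1)X$ such that $\bar\rho$ has a crystalline lift of every strongly positive Hodge type $\lambda$ with $[\lambda]=\mu$.
\item Assume $G$ has connected center. Let $\Sigma_0\ni\sigma_0$ contain one lift of each embedding of $k$. Then $\bar\rho$ has a crystalline lift such that, for every simple $\alpha$, we have $1\le\langle\lambda_\sigma,\alpha\rangle\le p$ for $\sigma\in\Sigma_0$ and $\langle\lambda_\sigma,\alpha\rangle=1$ for $\sigma\notin\Sigma_0$.
\end{enumerate}
\end{cor}

\begin{proof}
Part (1) restates Theorem \ref{thm:oneclass}. For (2), put $a_{\sigma,\alpha}=0$ for $\sigma\notin\Sigma_0$. For each simple $\alpha$, choose digits $0\le a_{\sigma,\alpha}\le p-1$ for $\sigma\in\Sigma_0$, not all zero, such that
\[
\sum_{\sigma\in\Sigma}p^{i(\sigma)}(1+a_{\sigma,\alpha})\equiv\langle\mu,\alpha\rangle\pmod{q_K-1}.
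\]
This is possible because the non-zero digit strings represent $1,\dots,q_K-1$. Since the center is connected, the pairings of a cocharacter with the simple roots can be prescribed freely. Choose $\lambda_\sigma$ with $\langle\lambda_\sigma,\alpha\rangle=1+a_{\sigma,\alpha}$. Then $\mu-[\lambda]$ is represented by a central cocharacter. Add it to $\lambda_{\sigma_0}$ and apply (1).
\end{proof}

\subsection{Trianguline lifts}

Assume from now on that $G$ has connected center and simply connected derived group. Write $\cR(\eta)$ for the rank one $(\varphi,\Gamma)$-module attached to a character $\eta$ of $K^\times$. The $T$-quotient of a $B$-module is given by a character $\delta:K^\times\to T(E)$, which we call its \emph{diagonal}.

Call $\delta$ \emph{regular} if $H^0$ and $H^2$ of $\cR(\beta\circ\delta)$ vanish for all positive roots $\beta$. By \cite[\S6.2]{KPX14}, this means that no $\beta\circ\delta$ has the form $\prod\sigma(z)^{-k_\sigma}$ or $|z|\prod\sigma(z)^{1+k_\sigma}$ with all $k_\sigma\ge0$. It is an open condition. We use two further results on families over an affinoid algebra $A$.
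\begin{itemize}
\item The cohomology of a $(\varphi,\Gamma)$-module is computed by a perfect complex in degrees $[0,2]$, compatibly with base change \cite[\S4.4]{KPX14}.
\item The functor $D_\rig$ is fully faithful on families of Galois representations. A family of $(\varphi,\Gamma)$-modules that is \'etale at a point comes from a family of Galois representations over an affinoid neighborhood of that point \cite[Theorem 0.2]{KL10}, \cite[Theorem 2.2.17]{KPX14}.
\end{itemize}

\begin{dfn}
Let $\cT(\bar\rho)$ be the set of regular $\delta$ for which there is a lift $\rho$ of $\bar\rho$ such that $D_\rig(\rho)$ is induced from a $B$-module with diagonal $\delta$. Let $\cW(\bar\rho)$ be the set of restrictions to $\cO_K^\times$ of elements of $\cT(\bar\rho)$.
\end{dfn}

For a simple root $\alpha$, let $B_\alpha=T\ltimes U_\alpha$, viewed as a quotient of $B$.

\begin{lem}\label{lem:deform}
Let $D$ be a $B$-module with regular diagonal that induces $D_\rig(\rho)$, where $\rho:G_K\to G(\cO)$ lifts $\bar\rho$. Let $B'$ be $T$ or $B_\alpha$. Let $D'_A$ be a family of $B'$-modules over a reduced affinoid $\operatorname{Sp}A$, whose fiber at an $E$-point $x$ is the $B'$-quotient of $D$. Then for every $E$-point $y$ close enough to $x$, the module $D'_y$ lifts to a $B$-module with regular diagonal that induces $D_\rig(\rho_y)$ for a lift $\rho_y$ of $\bar\rho$.
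\end{lem}

\begin{proof}
Shrink $\operatorname{Sp}A$ so that the diagonal $\delta_A$ is regular at every point. For each positive root $\beta$, the module $\cR_A(\beta\circ\delta_A)$ then has $H^0=H^2=0$, and its $H^1$ commutes with base change.

Factor $B\to B'$ into surjections whose kernels are root groups. At the step with kernel $U_\beta$, the obstruction to lifting a family lies in $H^2(\cR_A(\beta\circ\delta_A))$. The lifts form a torsor under $H^1(\cR_A(\beta\circ\delta_A))$. This is the argument of Proposition \ref{prop:rep}(2) over the Robba ring; see also the proof of \cite[Theorem A]{CMQ26}. So at each step there is a lift with the prescribed fiber at $x$. We obtain a family $D_A$ of $B$-modules that lifts $D'_A$ and has fiber $D$ at $x$.

Let $V$ be a faithful representation of $G$. After shrinking, $D_A(V)$ comes from a family of Galois representations. Every representation of $G_E$ is a summand of a sum of tensor products of copies of $V$ and its dual. By full faithfulness, the $G$-module induced by $D_A$ comes from a $G$-torsor over $A$ with a $G_K$-action.

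Since $G$ is smooth, the trivialization at $x$ given by $\rho$ extends to a neighborhood. This gives a continuous $\rho_A:G_K\to G(A)$ with fiber $\rho$ at $x$. Its matrix coefficients form a bounded subset of $A$. So $\rho_y\to\rho$ uniformly as $y\to x$. For $y$ close to $x$, the representation $\rho_y$ is therefore integral and reduces to $\bar\rho$.
\end{proof}

\begin{prop}\label{prop:fern}
Let $\lambda$ be positive.
\begin{enumerate}
\item If $\eta\in\cW(\bar\rho)$ and $E$ is large enough, then every character $\cO_K^\times\to T(E)$ that is uniformly close enough to $\eta$ lies in $\cW(\bar\rho)$.
\item If $z^\lambda\in\cW(\bar\rho)$, then $\bar\rho$ has a crystalline lift of Hodge type $\lambda$.
\item If $z^\lambda\chi\in\cW(\bar\rho)$ with $\chi$ of finite order, then $z^\lambda w(\chi)\in\cW(\bar\rho)$ for every $w$ in the Weyl group.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:deform} with $B'=T$ to the universal character. It shows that $\cT(\bar\rho)$ is open, which proves (1).

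In (2) and (3), write the corresponding element of $\cT(\bar\rho)$ as $\delta=z^\lambda\chi$, where $\chi$ is now a smooth character of $K^\times$. By openness, we may perturb $\chi(\pi)$ so that
\begin{equation}\label{eq:generic}
\beta(\chi(\pi))\notin\{1,q_K,q_K^{-1}\}\quad\text{for all roots }\beta.
\end{equation}
Then $z^\lambda w(\chi)$ is regular for every $w$.

In (2), $\chi$ is unramified. On $D_\cris(\cR(\beta\circ\delta))$, the operator $\varphi^{[k:\bF_p]}$ acts by $\beta(\chi(\pi))\ne q_K^{-1}$. So Lemma \ref{lem:crys} applies and proves (2).

For (3), it suffices to treat a simple reflection $w=s_\alpha$. Let $P_\alpha\supset B$ be the corresponding minimal parabolic. By the assumptions on $G$, its Levi subgroup is the product of $\GL_2$ and a torus. So a $B_\alpha$-module with diagonal $\delta$ amounts to an extension
\[
0\to\cR(z^{k_1}\chi_1)\to D'\to\cR(z^{k_2}\chi_2)\to0,\qquad k_{1,\sigma}>k_{2,\sigma}\text{ for all }\sigma.
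\]
By Lemma \ref{lem:crys} over a finite extension, every such $D'$ is potentially semistable. By \eqref{eq:generic}, its $(\varphi,N,G_K)$-module is canonically the direct sum of the rank one modules $\mathbf D_1$, $\mathbf D_2$ attached to $\chi_1$, $\chi_2$.

At $\sigma$, the non-trivial step of the filtration is a line spanned by $e_{2,\sigma}+x_\sigma e_{1,\sigma}$, for fixed bases $e_{i,\sigma}$ coming from $\mathbf D_i$. Berger's equivalence identifies the space of extensions linearly with $\{(x_\sigma)\}=E^\Sigma$. Suppose all $x_\sigma$ are non-zero. Then the filtration induced on $\mathbf D_2$ has weights $k_1$. So $D'$ has a saturated submodule $\cR(z^{k_1}\chi_2)$ with quotient $\cR(z^{k_2}\chi_1)$.

Apply Lemma \ref{lem:deform} with $B'=B_\alpha$ to the universal extension over a ball in $E^\Sigma$. We may then assume that our $B$-module has all $x_\sigma\ne0$. The second triangulation of $D'$ gives a second reduction to $B$ of the induced $P_\alpha$-module. Its diagonal is $z^\lambda s_\alpha(\chi)$, and it induces the same $G$-module.
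\end{proof}

\subsection{Universal Hodge types}

\begin{thm}\label{thm:universal}
Assume $G$ has connected center and simply connected derived group. Every congruence class in $X^\Sigma$ contains a congruence class $\Omega$ such that, for every positive $\lambda\in\Omega$, every $\bar\rho:G_K\to G(\bFp)$ compatible with $\lambda$ has a crystalline lift of Hodge type $\lambda$.
\end{thm}

\begin{proof}
After shrinking, the given class is $\lambda_0+p^amX^\Sigma$, where $p\nmid m$ and $q_K-1$ divides $m$. Compatibility with a member of this class is the same as compatibility with $\lambda_0$.

By Theorem \ref{thm:oneclass}, all points of a component $\cC$ of $\cX_{G,\red}$ have crystalline lifts of a common Hodge type. So either all of them are compatible with $\lambda_0$, or none is. There are finitely many components, and we can shrink the class once for each. By Corollary \ref{cor:spread}, it therefore suffices to find $\Omega$ for a single compatible $B$-valued representation $\bar\rho=\bar\rho_\cC$. Let $\mu$ be the class of $\bar\delta_\cC$.

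Let $X'\subset X$ be the coroot lattice. Since the derived group is simply connected, $X_*(G^{\mathrm{ab}})=X/X'$. Compatibility thus says that $[\lambda_0]-\mu$ is represented by an element of $X'$. Let $w=s_1\cdots s_l$ be a Coxeter element. For $\xi\in X$,
\[
\xi-w\xi=\sum_i\langle s_{i+1}\cdots s_l\xi,\alpha_i\rangle\,\alpha_i^\vee.
\]
The coefficients depend unitriangularly on the integers $\langle\xi,\alpha_i\rangle$. These integers are arbitrary, since the center is connected. Hence $(w-1)X=X'$, and we can choose $\xi$ with
\[
[\lambda_0]=\mu-\xi+w\xi.
\]

By the Chinese remainder theorem, there is $\lambda_1\equiv\lambda_0\pmod{p^a}$ with $[\lambda_1]=\mu-\xi$. We may take $\langle\lambda_{1,\sigma},\alpha\rangle\ge2$ for all $\sigma$ and all simple $\alpha$. Then $\bar\delta_\cC$ has a potentially crystalline lift equal to $z^{\lambda_1}\cdot(\xi\circ\omega)$ on $\cO_K^\times$. The component of the lifting ring through this lift consists of its unramified twists.

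By Theorem \ref{thm:parabolic}, $\bar\rho$ has a $B$-valued lift whose diagonal $\delta$ is one of these twists. The character $\delta$ is regular. Indeed, each $\beta\circ\delta$ is unitary with all weights at least $2$, whereas $|z|\prod\sigma(z)^{1+k_\sigma}$ is unitary only if all $k_\sigma$ vanish. By Proposition \ref{prop:fern}(3),
\[
\eta:=z^{\lambda_1}\cdot(w\xi\circ\omega)\in\cW(\bar\rho).
\]

For $b\ge a$, let $\Omega_b$ be the congruence class defined by $\lambda\equiv\lambda_1\pmod{p^b}$ and $\lambda\equiv\lambda_0\pmod m$. It lies in the given class. Let $\lambda\in\Omega_b$. On the roots of unity of order prime to $p$ we have $z^\lambda=\eta$, because $[\lambda]=[\lambda_1]+w\xi$. On $1+\pi\cO_K$, the ratio $z^\lambda/\eta=z^{\lambda-\lambda_1}$ tends to $1$ as $b\to\infty$, uniformly in $z$ and $\lambda$. By Proposition \ref{prop:fern}(1) and (2), we can take $\Omega=\Omega_b$ for $b$ large.
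\end{proof}

\section{Crystalline lifts for the exceptional group $G_2$}\label{sec:G2}

\begin{proof}[Proof of Theorem \ref{thm:1}]
The group $G_2$ is both adjoint and simply connected. So it satisfies the hypotheses of Section \ref{sec:weights}, and every $\bar\rho$ is compatible with every Hodge type. The first assertion of (1) is therefore Theorem \ref{thm:universal}. If $q_K=2$, the group $X/(q_K-1)X$ is trivial, and the second assertion follows from Corollary \ref{cor:small}(1). Part (2) follows from Corollary \ref{cor:small}(2). Part (3) is Theorem \ref{thm:parabolic} with $*=\cris$ and $K'=K$.
\end{proof}

The same proof gives Theorem \ref{thm:1} for $F_4$ and $E_8$.

\end{document}
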